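\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\O{\mathcal O}
\def\N{\mathcal N}
\def\M{\mathcal M}
\def\G{\mathcal G}
\def\D{\mathbb D}
\def\z{\mathbb Z}
\def\q{\mathbb Q}
\def\a{\mathbb A}
\def\C{\mathbb C}
\def\f{\mathbb F}
\def\bV{\mathbf V}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Lie{\operatorname{Lie}}
\def\Pic{\operatorname{Pic}}
\def\fl{\operatorname{Fil}}
\def\GO{\operatorname{O}}
\def\SO{\operatorname{SO}}

\title[A Torelli theorem for K3 surfaces of finite height]{Quaternionic Abelian varieties and a Torelli theorem for K3 surfaces of finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every K3 surface of finite height $h\geq2$ in odd characteristic we attach an Abelian $22$-fold with quaternionic multiplication, which determines the surface, its line bundles and its automorphisms. The construction rests on an isomorphism between the non-ordinary locus of an orthogonal Shimura variety and a PEL moduli space without complex points, away from finitely many superspecial points.
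\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex K3 surface is determined by the Hodge structure on its second cohomology. In characteristic $p>2$, equally simple invariants are known at the two ends of the height stratification. An ordinary surface has a canonical lift and hence a Hodge structure (\cite{nygaard}, \cite{taelman}). A supersingular surface is determined by its crystal (\cite{ogus2}, and \cite{bragg} for $p=3$). For the heights $h=2,\dots,10$ the crystal depends on $h$ alone. What is available here is a Torelli theorem in terms of filtered derived categories \cite{olsson}, and the injectivity of the Kuga--Satake period map \cite{mp2}. The target of that map is defined as the reduction of a Shimura variety, and it depends on a polarization.

This paper shows that for these heights an Abelian variety with endomorphisms takes the place of the Hodge structure. Throughout, $p$ is an odd prime, $k=\overline\f_p$, and $k'$ is an algebraically closed extension of $k$ with Witt ring $W$ and Frobenius $\sigma$. We fix a supersingular elliptic curve $E/k$ and put $\O=\End(E)$. For an Abelian variety $J$ we write $V^pJ$ for its Tate module over the ring $\a^p$ of finite adeles away from $p$, and $\D(J)=H^1_{cris}(J^t)$ for its covariant Dieudonn\'e module. We fix a basis $e_0,e_1$ of $\D(E)$ with $Fe_0=Ve_0=e_1$ and $Fe_1=Ve_1=pe_0$.

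\begin{thm}
\label{torelli}
To every K3 surface $X/k'$ of height $2\leq h\leq10$ one can attach, functorially for isomorphisms, an Abelian $22$-fold $J(X)$ with an action of $\O$ and a symmetric isomorphism $b:J(X)\rightarrow J(X)^t$, such that the following hold:
\begin{itemize}
\item[(i)]
Put $H=H^2_{cris}(X/W)$ and let $\phi$ be its Frobenius divided by $p$. There are functorial $\O$-linear isomorphisms
\begin{align*}
T_\ell J(X)&\cong H^2(X,\z_\ell(1))\otimes T_\ell E\qquad(\ell\neq p),\\
\D(J(X))&\cong(H\cap\phi H)\otimes e_0\ \oplus\ (H+\phi H)\otimes e_1,
\end{align*}
under which $b$ is the cup product times the Weil pairing of $E$.
\item[(ii)]
These isomorphisms identify $\Pic X$ with $\Hom_\O(E,J(X))$.
\item[(iii)]
An $\O$-linear isomorphism $J(X)\rightarrow J(X')$ which preserves $b$ and sends some ample class to an ample class is induced by a unique isomorphism $X\rightarrow X'$.
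\end{itemize}
In particular, $X\cong X'$ if and only if there is an $\O$-linear isomorphism $J(X)\cong J(X')$ preserving $b$.
\end{thm}

One may think of $J(X)$ as the intermediate Jacobian of the threefold $X\times E$. Its slopes are $\frac12$ and $\frac12\pm\frac1h$, so there is no such Abelian variety for $h=1$. It cannot be lifted to characteristic zero with its $\O$-action, because the two eigenspaces of $\z_{p^2}\subset\O\otimes\z_p$ in its Lie algebra have the unequal dimensions $20$ and $2$.

We deduce theorem \ref{torelli} from a comparison of two moduli spaces. Let $V$ be a quadratic $\q$-space of signature $(n-2,2)$ with a self-dual $\z_{(p)}$-lattice $L$, and let $K\subset\GO(V\otimes\a^p)$ be a small compact open subgroup. Let $S_K/k$ be the special fiber of the Shimura variety of $\GO(V)$. It carries a lisse $\a^p$-sheaf $\bV$ and a crystal $H$, both of rank $n$. Let $S_K^\circ\subset S_K$ be the reduced locus of points which are neither ordinary nor superspecial. On the other side, let $\N_K^\circ/k$ classify the non-superspecial, $p$-principally polarized Abelian $n$-folds with an $\O$-action of signature $(n-2,2)$ and a level structure modelled on $V\otimes V^pE$. Precise definitions are given in subsections \ref{problem} and \ref{known}.

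\begin{thm}
\label{moduli}
For $n\geq9$ there are Hecke equivariant isomorphisms $\theta:S_K^\circ\rightarrow\N_K^\circ$. The pull-back $J$ of the universal Abelian scheme has the following properties, compatibly with $\O$-actions, pairings, level structures and Hecke operators:
\begin{itemize}
\item[(a)] $V^pJ\cong\bV\otimes V^pE$.
\item[(b)] $\D(J)\cong(H\cap\phi H)\otimes e_0\oplus(H+\phi H)\otimes e_1$.
\item[(c)] At every geometric point $x$, these isomorphisms identify $\Hom_\O(E,J_x)\otimes\q$ with the space $V_x$ of special quasi-endomorphisms.
\end{itemize}
\end{thm}

The starting point for both theorems is B\"ultel's paper \cite{bultel} on Zarhin's microweight conjecture \cite{zarhin}. His counterexamples include Abelian varieties with definite quaternion multiplication, some of which go back to Oort and van der Put \cite{put}. He conjectures that a certain moduli space of such $6$-folds is the reduction of an orthogonal Shimura curve over a real quadratic field. He supports this by heuristically tensoring an orthogonal motive with a supersingular Abelian variety, and that idea is the one carried out here. Theorem \ref{moduli} is the counterpart of his conjecture over $\q$, where the ordinary locus has to be discarded. We do not treat the real quadratic case itself. We do obtain a geometric source of counterexamples:

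\begin{cor}
\label{micro}
If $X$ is as in theorem \ref{torelli} and its Picard number is odd, then $J(X)$ violates Zarhin's conjecture for every $\ell\neq p$.
\end{cor}

Other unexpected descriptions of special fibers of Shimura varieties appear in \cite{pel} and \cite{hoften}. Our method is to construct $J$ by hand along a supersingular subvariety, extend it to the formal neighbourhood, and algebraize. The last step is possible because the subvariety is cut out by few ample divisors, most of which are the higher Hasse invariants of \cite{geer} and \cite{ogus3}. The strategy of extending an Abelian scheme from an ample subvariety by means of its $p$-divisible group was used earlier by Krishnamoorthy and P\'al \cite{pal}. Sections \ref{first} and \ref{second} prove theorem \ref{moduli}. Section \ref{K3} combines it with Madapusi Pera's results on the period map.

\section{The quaternionic moduli space}
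\label{first}

From now on $n\geq9$ and $m=\lfloor n/2\rfloor$, so that $m+1\leq n-4$.

\subsection{A Morita equivalence}

The ring $\O\otimes\z_p=\End(\D(E))$ is generated by a diagonal subring $\z_{p^2}$ and by the element $\Pi$ with $\Pi e_0=e_1$ and $\Pi e_1=pe_0$. The main involution is non-trivial on $\z_{p^2}$ and sends $\Pi$ to $-\Pi$. We use the indices $0$ and $1$ for the eigenspaces on which $\z_{p^2}$ acts as it does on $e_0$ and on $e_1$.

Call a Dieudonn\'e module $D$ of rank $2n$ over $k'$ \emph{quaternionic} if it has an $\O$-action and a principal quasi-polarization inducing the main involution. Since $\O\otimes W[\frac1p]$ is a matrix algebra, we can write $D[\frac1p]=U\otimes\D(E)$. Here $(U,\phi)$ is an isocrystal of dimension $n$ with a symmetric form satisfying $(\phi x,\phi y)=\sigma(x,y)$. The quaternionic modules in $U\otimes\D(E)$ are exactly the sums $D=P_0e_0\oplus P_1e_1$, where $P_0$ and $P_1$ are mutually dual lattices with
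\begin{equation}
\label{chain}
pP_1\subset P_0\subset P_1,\qquad\phi P_0\subset P_1,\qquad p\phi P_1\subset P_0.
\end{equation}
Indeed, these inclusions express stability under $\Pi$ and $F$, and stability under $V$ follows by duality. The Lie algebra $D/VD$ has the eigenspaces
\begin{equation}
\label{lie}
\Lie_0=P_0/p\phi^{-1}P_1,\qquad\Lie_1=P_1/\phi^{-1}P_0.
\end{equation}
As $\phi$ preserves volumes, $\dim\Lie_1$ is the length of $P_1/P_0$. The module is superspecial, meaning $FD=VD$, if and only if $\phi P_0=\phi^{-1}P_0$.

\subsection{On K3 lattices}

A \emph{K3 lattice} is a self-dual lattice $H\subset U$ such that $(H+\phi H)/H$ has length one. We call it \emph{non-ordinary} if $p\phi^2H\subset H$, \emph{superspecial} if $\phi^2H=H$, and \emph{supersingular} if all slopes of $U$ vanish. We put
$$D(H)=(H\cap\phi H)e_0\oplus(H+\phi H)e_1.$$

\begin{lem}
\label{lattice}
\begin{itemize}
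\item[(i)]
If $H$ is a non-ordinary K3 lattice, then $D(H)$ is quaternionic with $\dim\Lie_1=2$. It is superspecial if and only if $H$ is. If it is not, then $H=P_0+\phi^{-1}P_0$.
\item[(ii)]
Suppose that $U$ contains no $\phi$-stable self-dual lattice. Then every non-superspecial quaternionic module in $U\otimes\D(E)$ with $\dim\Lie_1=2$ is of this form.
\end{itemize}
\end{lem}
\begin{proof}
(i) The lattices $P_0=H\cap\phi H$ and $P_1=H+\phi H$ are dual, and $P_1/P_0$ is the direct sum of the lines $H/P_0$ and $\phi H/P_0$. All of \eqref{chain} is clear except for $p\phi^2H\subset H$, which is assumed. If $\phi^2H=H$, then $\phi P_0=P_0$ and $D(H)$ is superspecial.

Suppose $\phi^2H\neq H$. The plane $P_1/P_0$ has just two isotropic lines, so $H$ and $\phi H$ are the only self-dual lattices containing $P_0$. Hence $\phi P_0\neq P_0$. It follows that $P_0+\phi^{-1}P_0=H$ and $P_0+\phi P_0=\phi H$. These differ, so $\phi P_0\neq\phi^{-1}P_0$.

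(ii) We have $\phi P_0\neq P_0$. By \eqref{chain} the lattice $H=P_0+\phi^{-1}P_0$ is integral. It strictly contains $P_0$, which has colength two in its dual, so $H$ is self-dual. The self-dual lattice $\phi H$ contains $P_0$ too, and it differs from $H$ by assumption. Thus $P_0=H\cap\phi H$ and $P_1=H+\phi H$. The last inclusion of \eqref{chain} gives $p\phi^2H\subset H$.
\end{proof}

A family of K3 lattices over a perfect $k$-scheme $T$ is a vector bundle $H$ over $W(\O_T)$ with a perfect symmetric form and an isometry $\phi:\sigma^*H[\frac1p]\rightarrow H[\frac1p]$, all of whose geometric fibers are K3 lattices. Then $p\phi$ has constant rank one modulo $p$. We define a line bundle $\omega$ on $T$ by the first of the following formulas. The other two follow by applying $\phi$ and by duality:
\begin{equation}
\label{omega}
H/(H\cap\phi^{-1}H)=\omega^{-1},\qquad(H+\phi H)/H\cong\omega^{-p},\qquad H/(H\cap\phi H)\cong\omega^p.
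\end{equation}
We need the higher Hasse invariants in the following form.

\begin{lem}
\label{hasse}
Let $T$ be a closed subscheme of a projective $k$-scheme $\overline T$ with an ample line bundle $\mathcal L$. Suppose that the perfection of $T$ carries a family of non-ordinary K3 lattices of rank $n$, and that $\mathcal L$ pulls back to a positive power of $\omega$. Then there are $m-1$ sections of positive powers of $\mathcal L$ over $\overline T$ whose common zeros on $T$ are all supersingular.
\end{lem}
\begin{proof}
Let $T_h$ be the closed perfect subscheme on which $p\phi^jH\subset H$ for $0\leq j\leq h$. By assumption $T_2$ is everything. On $T_h$ consider the pairing
$$(x,y)\mapsto p^2(\phi^{h+1}x,y)\bmod p\qquad(x,y\in H).$$
It vanishes if $x\in\phi^{-1}H$ or $y\in\phi H$. By \eqref{omega} it is therefore a section of $\omega^{p^{h+1}-p}$, and its zero locus is $T_{h+1}$. A power of this section descends to the corresponding reduced subscheme of $T$, and a further power extends to $\overline T$. So $m-1$ sections cut out $T_{m+1}$ in $T$.

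At a geometric point of $T_{m+1}$ put $H_j=H+\dots+\phi^jH$. For $j\leq m+1$ we have $(H_j,H_j)\subset p^{-1}W$. Hence $H_j/H$ is a totally isotropic subspace of $p^{-1}H/H$ and has dimension at most $m$. So $H_j=H_{j+1}$ for some $j$. This lattice is $\phi$-stable, and the point is supersingular.
\end{proof}

\subsection{The moduli problem}
\label{problem}

Call $K$ \emph{small} if it stabilizes a self-dual lattice in the symplectic module $V\otimes V^pE$ and acts trivially on it modulo some integer $\geq3$ prime to $p$. For a connected $k$-scheme $T$, let $\N_K(T)$ be the set of isomorphism classes of the following data:
\begin{itemize}
\item
An Abelian $n$-fold $J/T$ up to prime-to-$p$ isogeny, with an action of $\O\otimes\z_{(p)}$ such that $\Lie_1J$ has rank $2$.
\item
A $p$-principal quasi-polarization $\lambda$ inducing the main involution.
\item
A $\pi_1(T)$-stable $K$-orbit $\eta$ of $\O$-linear isomorphisms $V\otimes V^pE\rightarrow V^pJ$ which preserve the Weil pairings.
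\end{itemize}
As in \cite[Section 5]{kottwitz}, this functor is represented by a scheme which is finite over a moduli scheme of principally polarized Abelian $n$-folds. In particular it has finitely many superspecial points, and we let $\N_K^\circ$ be their complement.

By a \emph{triple} we mean $(V',H,\eta)$, where $V'$ is a positive definite $\q$-space of dimension $n$, $H$ is a K3 lattice in $(V'\otimes W(k)[\frac1p],1\otimes\sigma)$, and $\eta$ is a $K$-orbit of isometries $V\otimes\a^p\rightarrow V'\otimes\a^p$.

\begin{lem}
\label{triple}
At every geometric point of $\N_K^\circ$ we have $\D(J)=D(H)$ for a unique non-ordinary K3 lattice $H$. A supersingular $k$-point of $\N_K^\circ$ is determined by the triple $(\Hom_\O(E,J)\otimes\q,H,\eta)$.
\end{lem}
\begin{proof}
If $J$ is supersingular, then $V'=\Hom_\O(E,J)\otimes\q$ has dimension $n$ and $V'\otimes E\rightarrow J$ is a quasi-isogeny. The polarization makes $V'$ positive definite, and $\eta$ shows that $V'\otimes\q_\ell\cong V\otimes\q_\ell$ for all $\ell\neq p$. So $V$ and $V'$ have the same discriminant.

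Suppose that $U$ contained a $\phi$-stable self-dual lattice. Then $J$ would be supersingular and $V'\otimes\q_p$ would contain a self-dual lattice, so $V'\otimes\q_p\cong V\otimes\q_p$. This contradicts Hilbert reciprocity, since the real Hasse invariants of the signatures $(n,0)$ and $(n-2,2)$ differ. Lemma \ref{lattice} now gives the first claim. The second holds because $J$ is recovered from $V'\otimes E$ and $D(H)$.
\end{proof}

\subsection{Deformations}

\begin{lem}
\label{smooth}
The scheme $\N_K^\circ$ is smooth of dimension $n-3$. In its completion at a $k$-point, the locus to which a given $\O$-linear homomorphism $f:E\rightarrow J$ extends is defined by one equation.
\end{lem}
\begin{proof}
Let $R'\rightarrow R$ be a square-zero extension of local Artin $k$-algebras, and let an $R$-point be given. Let $D_0\oplus D_1$ be the value of its Dieudonn\'e crystal on $R'$. The polarization $\langle\,,\rangle$ puts $D_0$ and $D_1$ in duality. By the theorems of Serre--Tate and Grothendieck--Messing, lifts to $R'$ correspond to $\Pi$-stable lifts $\fl_0\oplus\fl_0^\perp$ of the Hodge filtration, where $\fl_0\subset D_0$ has rank two.

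The maps $\Pi:D_0\rightarrow D_1$ and $\Pi:D_1\rightarrow D_0$ compose to zero in either order. At the closed point their ranks are $n-2$ and $2$, which add up to $n$. So they form a split exact complex, and $Q=\Pi D_1$ is a direct summand of rank two. The symmetric form $\langle x,\Pi y\rangle$ on $D_0$ has radical $Q$. The same form on $D_1$ induces a non-degenerate form on $Q$. At the closed point both $\Pi\fl_0$ and $\Pi\fl_0^\perp$ are non-zero, by \eqref{lie} and $\phi P_0\neq P_0$.

The condition $\Pi\fl_0^\perp\subset\fl_0$ says that $\Pi\fl_0^\perp$ is isotropic in $Q$. It must then be the unique isotropic line $B\subset Q$ which lifts the given one. The preimage of $B$ in $D_1$ is $B^\perp$, so the condition is equivalent to $B\subset\fl_0$. The condition $\Pi\fl_0\subset\fl_0^\perp$ says that $\fl_0$ is totally isotropic in $D_0$.

Thus the admissible filtrations, over $R$ as well as over $R'$, correspond to isotropic lines $\fl_0/B$ in $D_0/B$ with prescribed reduction. These are points of a quadric in $\mathbb P^{n-2}$. The quadric is smooth at the point in question, as $\fl_0\not\subset Q$. This proves the first claim.

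The homomorphism $f$ lifts if and only if $f(e_1)=\Pi f(e_0)$ is orthogonal to $\fl_0$. It is automatically orthogonal to $B$, so the obstruction is a single scalar. Let $I$ be the ideal of the locus and $\mathfrak m$ the maximal ideal of the completed local ring. Applying the above modulo $\mathfrak mI$ shows that $I/\mathfrak mI$ is generated by one element, and hence so is $I$.
\end{proof}

\subsection{Degenerations}

\begin{prop}
\label{meets}
Every connected component of $\N_K^\circ$ contains a supersingular point.
\end{prop}
\begin{proof}
Suppose that a point of $\N_K$ over $k((t))$ has semistable bad reduction. The character group of the toric part, tensored with $\z_{(p)}$, is a free $\O\otimes\z_{(p)}$-module of some rank $r\geq1$. So the torus contributes $2r$ to the dimension of $\Lie_1$. Hence $r=1$, and the Abelian part has $\Lie_1=0$, which forces it to be superspecial.

Consequently the closure of the image of $\N_K$ in the minimal compactification of the Siegel moduli space \cite[Chapter V]{chai} has only finitely many boundary points. Choose an ample divisor which avoids them and the superspecial points. Its preimage in a given component of $\N_K^\circ$ is a projective scheme $T$ of dimension at least $n-4$.

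By lemma \ref{triple}, the map $\Pi:\Lie_0\rightarrow\Lie_1$ has constant rank one. So $H=P_0+\phi^{-1}P_0$ is a family of non-ordinary K3 lattices over the perfection of $T$. From \eqref{lie} and \eqref{omega} we get $\det\Lie_1\cong\omega^{-1-p}$. The map $P_0/p\rightarrow H/p$ has isomorphic kernel and cokernel, so $\det(P_0/p)\cong\det(H/p)$ has order at most two. Since $\fl_0$ is dual to $\Lie_1$, we have $\det\Lie_0\cong\det(P_0/p)\otimes\det\Lie_1$. The ample bundle $(\det\Lie J)^{-2}$ therefore pulls back to $\omega^{4(p+1)}$. We conclude by lemma \ref{hasse}, as $\dim T\geq m-1$.
\end{proof}

\section{The orthogonal moduli space}
\label{second}

\subsection{On work of Kisin, Madapusi Pera, Howard and Pappas}
\label{known}

Let $\mathcal X$ be the space of oriented negative planes in $V\otimes\mathbb R$. For small $K$ the quotient
$$\GO(L)\backslash(\mathcal X\times\GO(V\otimes\a^p))/K$$
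is a finite disjoint union of Shimura varieties for $\SO(V)$ with hyperspecial level at $p$. It has a smooth integral canonical model over $\z_{(p)}$, whose fiber over $k$ is $S_K$. We use the following known facts.

\begin{itemize}
\item[(S1)]
(\cite{kisin}, \cite[Sections 4, 5]{mp1}) There is a lisse $\a^p$-sheaf $\bV$ with a $K$-orbit $\eta$ of isometries $V\otimes\a^p\rightarrow\bV$. There is a self-dual crystal $H$ on $S_K$, with a Frobenius $\phi$ on $H[\frac1p]$, whose fibers are K3 lattices. The Hodge line $\omega\subset H/pH$ is fiberwise the image of $p\phi^{-1}H$. The Kodaira--Spencer map identifies the tangent bundle with $\Hom(\omega,\omega^\perp/\omega)$.
\item[(S2)]
(\cite[Sections 4--6]{mp1}) A finite \'etale cover $\tilde S$ of $S_K$ carries the Kuga--Satake Abelian scheme $A$, and it is finite over a Siegel moduli scheme. Both $\bV$ and $H$ are direct summands of the endomorphisms of the corresponding realizations of $A$. An element of $\pi_1(\tilde S)$ acting trivially on $\bV$ acts on $V^pA$ by a scalar. A quasi-endomorphism of $A_x$ is \emph{special} if its realizations lie in $\bV_x$ and $H_x[\frac1p]$, and these form a positive definite $\q$-space $V_x$. The special endomorphisms of given norm are parameterized by a scheme which is finite over $\tilde S$ and \'etale locally defined by one equation.
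\item[(S3)]
(\cite[Section 5]{mp3}) The scheme $S_K$ is open in a projective scheme with boundary of dimension at most one. A power of $\omega$ extends to an ample line bundle on it.
\item[(S4)]
(\cite[Sections 6, 7]{howard}) On the supersingular locus the spaces $V_x$ form an \'etale locally constant sheaf of rank $n$, and they span $\bV_x$ and $H_x[\frac1p]$. The map $x\mapsto(V_x,H_x,\eta_x)$ is a bijection from the supersingular $k$-points to the isomorphism classes of triples.
\end{itemize}

We also need three theorems of de Jong. Over a smooth $k$-scheme, $p$-divisible groups are equivalent to Dieudonn\'e crystals. Over any $k$-scheme of finite type, the Dieudonn\'e functor is fully faithful up to isogeny. Both results are in \cite{jong1}. Over a smooth curve, homomorphisms of $p$-divisible groups extend uniquely from the generic point \cite{jong2}.

\begin{lem}
\label{group}
The scheme $S_K$ has finitely many superspecial points, and $S_K^\circ$ is smooth of dimension $n-3$. For every smooth $k$-scheme $T$ mapping to the non-ordinary locus of $S_K$ there is a principally quasi-polarized $p$-divisible group $\G_T$ with $\O$-action whose Dieudonn\'e crystal is $D(H)$. Its formation commutes with change of $T$.
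\end{lem}
\begin{proof}
The image $\omega'\subset H/pH$ of $p\phi$ is a horizontal line subbundle. A point is non-ordinary if and only if $(\omega,\omega')=0$. It is superspecial if and only if $\omega=\omega'$, because a neighbour of $H$ is determined by its isotropic line. Along the reduced locus $\omega=\omega'$ the Hodge line is horizontal, so this locus is finite by (S1). At any other non-ordinary point, $\omega'$ is non-zero in $\omega^\perp/\omega$. So the equation $(\omega,\omega')$ has non-zero differential there, again by (S1).

Evaluate $H$ on a smooth formal lift, with a Frobenius, of an affine open of $T$. Since $p\phi$ has constant rank modulo $p$, the modules $H+\phi H$ and $H\cap\phi H$ are locally free and commute with base change. They are stable under the connection. The inclusions \eqref{chain} can be checked at Teichm\"uller points, where lemma \ref{lattice} provides them. So $D(H)$ is a Dieudonn\'e crystal.
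\end{proof}

\subsection{Algebraization}

Let $\overline S$ be the closure of $S_K^\circ$ in the compactification of (S3). Then $\overline S\setminus S_K^\circ$ has dimension at most one. So there are two sections of the ample bundle, or of powers of it, whose common zeros on $\overline S$ lie in $S_K^\circ$. Adding the $m-1$ sections of lemma \ref{hasse}, we obtain a reduced closed subscheme
$$Z\subset S_K^\circ$$
which consists of supersingular points and is cut out in $\overline S$, as a set, by $m+1\leq n-4$ sections of ample bundles. In particular:
\begin{equation}
\label{divisors}
\text{$Z$ meets every irreducible closed subset of $S_K^\circ$ of codimension at most one.}
\end{equation}
Let $\hat S$ be the formal completion of $S_K^\circ$ along $Z$.

\begin{lem}
\label{formal}
Every morphism from $\hat S$ to a quasi-projective $k$-scheme is induced by a morphism defined on an open neighbourhood of $Z$, whose germ is unique.
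\end{lem}
\begin{proof}
We treat each irreducible component $Y$ of $\overline S$ separately. We use the following theorem of Faltings (\cite{faltings}, see also \cite[Chapter 10]{badescu}). If a subset of an irreducible projective variety $Y$ is cut out by fewer than $\dim Y$ hyperplanes, then it is connected, and every formal meromorphic function along it is a rational function on $Y$. After a Veronese embedding this applies to $Z\cap Y$.

Embed the target in a projective space. Its coordinates pull back to sections $s_i$ of a line bundle on a connected regular formal scheme, and we may assume $s_0\neq0$. The quotients $s_i/s_0$ are then rational functions, and they define a rational map. Near a point $z\in Z$ the formal map is given by some quotients $s_i/s_j$ lying in $\hat\O_{Y,z}\cap k(Y)=\O_{Y,z}$. So the rational map is regular at $z$ and induces the formal one.
\end{proof}

\begin{prop}
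\label{exists}
There is a morphism $\theta:S_K^\circ\rightarrow\N_K^\circ$ with isomorphisms as in parts (a) and (b) of theorem \ref{moduli}, such that (c) holds at the points of $Z$.
\end{prop}
\begin{proof}
Write $\G$ for the group of lemma \ref{group} over $S_K^\circ$.

\emph{Step 1: the formal neighbourhood.} Let $Z'$ be a connected \'etale $Z$-scheme on which the sheaf of (S4) is constant, with value $V'$. Its crystalline realization is a morphism of $F$-isocrystals $V'\otimes\D(E)\rightarrow D(H)[\frac1p]$ which is bijective on fibers. By full faithfulness it comes from an $\O$-linear quasi-isogeny
$$(V'\otimes E)[p^\infty]\dashrightarrow\G$$
over $Z'$. By rigidity of quasi-isogenies, this extends uniquely to the infinitesimal neighbourhoods of $Z'$.

On each of these we obtain an Abelian scheme $J$, up to prime-to-$p$ isogeny, which is quasi-isogenous to $V'\otimes E$ and has $J[p^\infty]=\G$. The positive definite form on $V'$ gives a quasi-polarization. It induces the given one on $\G$, so it is $p$-principal. By (S4) we have $V^pJ=\bV\otimes V^pE$, so $\eta$ gives a level structure. All of this is canonical. It therefore descends to a morphism $\hat S\rightarrow\N_K$, together with the identifications of $J[p^\infty]$ and $V^pJ$. Property (c) holds on $Z$ by construction.

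\emph{Step 2: an open neighbourhood.} By lemma \ref{formal} this morphism comes from a morphism $\Omega\rightarrow\N_K$, where $\Omega\supset Z$ is open in $S_K^\circ$. By \eqref{divisors} the complement of any such open set has codimension at least two.

For every $r$, the scheme of isomorphisms $J[p^r]\cong\G[p^r]$ is affine and of finite type over $\Omega$, and it has a section over $\hat S$. By lemma \ref{formal} the section is defined near $Z$. Since $\Omega$ is smooth, it extends across codimension two to all of $\Omega$. By uniqueness these sections are compatible with each other and with the extra structure. So $J[p^\infty]\cong\G$ over $\Omega$. The same argument, applied to torsion of order prime to $p$, gives (a) over $\Omega$.

\emph{Step 3: the whole space.} Let $\Gamma\subset S_K^\circ\times\N_K$ be the closure of the graph, and let $\pi:\Gamma\rightarrow S_K^\circ$ be the projection. The sheaf $V^pJ$ extends to $S_K^\circ$ by (a). So the N\'eron--Ogg--Shafarevich criterion shows that $\pi$ is proper.

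Given $\gamma\in\Gamma(k)$, choose a smooth connected curve $T\rightarrow\Gamma$ which passes through $\gamma$ and meets $\pi^{-1}\Omega$. The groups $J_T[p^\infty]$ and $\G_T$ are generically isomorphic, hence isomorphic. So $J_\gamma[p^\infty]\cong\G_{\pi(\gamma)}$. Every fiber of $\pi$ therefore maps quasi-finitely to a single Ekedahl--Oort stratum of the Siegel moduli space. These strata are quasi-affine \cite{oort}, so the fibers are finite.

Thus $\pi$ is finite and birational onto a smooth scheme, hence an isomorphism. This defines $\theta$, and the identifications extend across codimension two as before. The image lies in $\N_K^\circ$ by lemma \ref{lattice}.
\end{proof}

\subsection{Proof of theorem \ref{moduli}}

We begin with a standard consequence of Zarhin's theorem on homomorphisms \cite[Chapitre XII]{moret}.

\begin{lem}
\label{spread}
Let $A_1$ and $A_2$ be Abelian schemes over a smooth connected $k$-scheme $T$. Let $u$ consist of a morphism $V^pA_1\rightarrow V^pA_2$ of lisse sheaves and a morphism $\D(A_1)[\frac1p]\rightarrow\D(A_2)[\frac1p]$ of $F$-isocrystals. If $u$ is induced by a quasi-homomorphism at one point $t\in T(k)$, then it is induced by a quasi-homomorphism over $T$.
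\end{lem}
\begin{proof}
Choose a finite field over which $T$, the $A_i$, the point $t$ and the quasi-homomorphism at $t$ are defined. The arithmetic fundamental group is generated by the geometric one and the Frobenius at $t$, so it commutes with the $\ell$-adic component $u_\ell$. By Zarhin's theorem $u_\ell\in\Hom(A_1,A_2)\otimes\q_\ell$. Specialization at $t$ is injective and defined over $\q$, and it sends $u_\ell$ to a rational element. Hence $u_\ell$ is rational. The other realizations of this quasi-homomorphism agree with $u$ at $t$, and so they agree everywhere.
\end{proof}

\emph{Property (c).} Let $x$ be a geometric point of $S_K^\circ$. Let $f$ be either a special endomorphism of $A_x$ or an $\O$-linear homomorphism $E\rightarrow J_x$. By (S2) in the first case and by lemma \ref{smooth} in the second, $f$ extends over an irreducible scheme $Y$ through $x$ which is finite over $S_K^\circ$ and has dimension at least $n-4$. By \eqref{divisors} some point of $Y$ maps to $Z$, where (c) is known.

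Choose a smooth connected alteration of $Y$ which maps to $\tilde S$. Apply lemma \ref{spread} to the realizations of $f$ on it, with the pair $(E,J)$ in the first case and the pair $(A,A)$ in the second. This gives both inclusions in (c).

\emph{Equivariance.} Two Abelian schemes satisfying (a), (b) and (c) have identified realizations. At a supersingular point the identification is a quasi-isogeny, by (c). Every component meets $Z$, so lemma \ref{spread} makes it a quasi-isogeny everywhere. It is prime to $p$ by (b). So $\theta$ and the identifications are unique, and hence compatible with change of $K$ and with Hecke operators.

\emph{The map $\theta$ is \'etale.} Both sides are smooth of dimension $n-3$. The inclusion $H\cap\phi H\subset H$ is a morphism of crystals. By \eqref{lie} it maps $\fl_0$ onto $\omega$ at every point, and hence over the reduced scheme $S_K^\circ$. If a tangent vector is killed by $\theta$, then $\fl_0$ is horizontal along it, and so is $\omega$. By (S1) the vector vanishes.

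\emph{The map $\theta$ is finite.} Let $T$ be a smooth curve with a point $t$, and let $T\rightarrow\N_K^\circ$ be a morphism with a lift $T\setminus\{t\}\rightarrow S_K^\circ$. After a finite cover of $T$, we may assume that the lift factors through $\tilde S$ and that $A$ is semistable at $t$. By (a) the inertia group at $t$ acts trivially on $\bV$. So it acts on $V^pA$ by unipotent scalars, that is, trivially. Thus $A$ has good reduction, and $T$ maps to the non-ordinary locus of $S_K$.

The generic isomorphism $J_T[p^\infty]\cong\G_T$ extends over $t$. Hence $H_t$ is not superspecial, by lemma \ref{lattice}, and $t$ maps to $S_K^\circ$. So $\theta$ is proper.

\emph{The map $\theta$ has degree one.} Let $y\in\N_K^\circ(k)$ be supersingular. Every point $x$ above $y$ is supersingular. By (a), (b) and (c), its triple is the one attached to $y$ in lemma \ref{triple}. By (S4) exactly one point $x\in S_K(k)$ has this triple. It lies in $S_K^\circ$ by lemma \ref{lattice}, and $\theta(x)=y$ by lemma \ref{triple}. In view of proposition \ref{meets}, the finite \'etale map $\theta$ has degree one over every component of $\N_K^\circ$. \qed

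\section{K3 surfaces}
\label{K3}

\subsection{On the period map}

In this section the second cohomology is twisted by $1$ and carries the negative of the cup product. Accordingly the K3 lattice $\Lambda$ has signature $(19,3)$. We fix $V$ and $L$ with $n=26$ and write $S$ for the limit over $K$ of the integral canonical models.

A \emph{datum} consists of a primitive vector $\xi_0\in\Lambda$ of negative norm, and of isometric embeddings
$$i:\xi_0^\perp\otimes\q\rightarrow V,\qquad j:\Lambda\otimes\z_p\rightarrow L\otimes\z_p$$
which agree on $\xi_0^\perp$. Data exist for every $\xi_0$. Indeed, embeddings $i_0$ and $j_0$ exist separately, because the codimensions are at least three. By Witt's theorem $gi_0=j_0$ on $\xi_0^\perp$ for some $g\in\GO(V\otimes\q_p)$. An orthogonal group is generated by reflections, so its rational points are dense in its $p$-adic points. Write $g=g'\gamma$ with $g'\in\GO(L\otimes\z_p)$ and $\gamma\in\GO(V)$, and take $i=\gamma i_0$ and $j=g'^{-1}j_0$.

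Let $C\subset V$ be the orthogonal complement of the image of $i$. It is positive definite, and $C\otimes\q_p$ contains both $j(\xi_0)$ and $j(\Lambda)^\perp$.

Let $\M/\z_{(p)}$ classify the triples $(X,\xi,\beta)$, where $(X,\xi)$ is a primitively polarized K3 surface lying in the smooth locus of its moduli stack, and $\beta:\Lambda\otimes\hat\z^p\rightarrow H^2(X,\hat\z^p)$ is an isometry sending $\xi_0$ to $\xi$. Surfaces of finite height lie in the smooth locus \cite[Section 2]{ogus1}. The following facts are due to Madapusi Pera \cite[Section 5]{mp2}; see also \cite{ito}.

\begin{itemize}
\item[(K1)]
The complex period map defined by $i$ extends to a morphism $\kappa:\M\rightarrow S$. It is equivariant for changes of $\beta$ and injective on geometric points. At $x=\kappa(X,\xi,\beta)$, the level structure $\eta$ identifies $C$ with a subspace of $V_x$. The map $\eta i\beta^{-1}$ identifies the primitive part of $H^2(X,\a^p)$ with $C^\perp\subset\bV_x$.
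\item[(K2)]
There is an isometric embedding of $F$-crystals $\rho:H^2_{cris}(X/W)\rightarrow H_x$. For every lift of $(X,\xi)$ to $W$, it corresponds to $j$ under the crystalline comparison isomorphisms. In particular $\rho(\xi)=j(\xi_0)$, and $H_x$ is the orthogonal sum of the image of $\rho$ and $j(\Lambda)^\perp\otimes W$.
\item[(K3)]
These maps identify $\xi^\perp\subset\Pic X\otimes\q$ with $C^\perp\subset V_x$.
\end{itemize}

In \cite{mp2}, (K2) is stated for primitive cohomology. Its extension by $\xi\mapsto j(\xi_0)$ is integral because both crystals are obtained from the corresponding Galois lattices by the Breuil--Kisin functor. For this see \cite[Theorem 14.6]{bms} and \cite[Section 1]{kisin}, and see \cite[Section 11]{ito} for the compatibility of the comparison isomorphisms.

\subsection{Proof of theorem \ref{torelli}}

\emph{Construction.} Let $X$ have finite height $h\geq2$. Choose a primitive polarization $\xi$, a datum of the same degree, and $\beta$. Put $x=\kappa(X,\xi,\beta)$. The K3 lattice $H=H^2_{cris}(X/W)$ is non-ordinary and not supersingular. By (K2) the same holds for $H_x$, so theorem \ref{moduli} provides $J_x$.

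By (c), $C\otimes E$ is an isogeny factor of $J_x$. Let $J_x'$ be its orthogonal complement. By (a), (b), (K1) and (K2), the rational realizations of
$$(\q\xi\otimes E)\times J'_x$$
are those of $H^2(X)$ tensored with those of $E$. Let $J(X)$ be the member of this isogeny class with the Tate modules and the Dieudonn\'e module $D(H)$ prescribed in (i). The form on $\q\xi$ and the polarization of $J_x'$ define a symmetric quasi-isogeny $-b$ to the dual. Its pairings are perfect at all primes, so $b$ is an isomorphism.

By (c) and (K3) we have $\Hom_\O(E,J(X))\otimes\q=\Pic X\otimes\q$. A class in this space is a homomorphism if and only if its realizations lie in $H^2(X,\z_\ell)$ and in $H\cap\phi H$. As the class is fixed by $\phi$, the last condition means that it lies in $H$. Now $\Pic X$ is saturated in \'etale cohomology by the Kummer sequence, and in crystalline cohomology by \cite[Section 1]{ogus1}. This proves (ii).

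\emph{Independence of the choices.} We claim that for two sets of choices, the identity of $H^2(X)$ is induced by a quasi-isogeny between the resulting Abelian varieties. It is then an isomorphism, and functoriality follows. For a change of $\beta$ the claim is the Hecke equivariance of $\kappa$ and $\theta$.

Now consider two polarizations, with data $(i,j)$ and $(i',j')$. The construction commutes with extension of $k'$, so we may assume that $k'$ is countable and embed $W$ in $\C$. Since $X$ has finite height, it has a lift $\tilde X/W$ to which all line bundles extend \cite[Section 4]{maulik}. For each datum choose a marking of $H^2(\tilde X_\C,\z)$ which sends its distinguished vector to its polarization. Use it as $\beta$, and use it to regard the embeddings as defined on this lattice. If $\tau$ is the period of $\tilde X_\C$, the two resulting points of $S(W)$ are $\tilde x=[i\tau,1]$ and $\tilde x'=[i'\tau,1]$.

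Let $\Theta$ be the transcendental lattice of $\tilde X_\C$. By Witt's theorem, the elements $\gamma\in\GO(V)$ with $\gamma i=i'$ on $\Theta$ form a coset of $\GO(i(\Theta)^\perp)$. By Witt's theorem for self-dual $\z_p$-lattices, some element of $\GO(L\otimes\z_p)$ carries $j$ to $j'$, and it is a $p$-adic point of this coset. By density we may choose $\gamma\in\GO(L)$. Then $\tilde x'=[i\tau,\gamma^{-1}]$ is a prime-to-$p$ Hecke translate of $\tilde x$.

Theorem \ref{moduli} therefore gives a quasi-isogeny $J_x\rightarrow J_{x'}$ whose realizations are those of $\gamma$. The space $i(\Theta)^\perp$ consists of Hodge classes at $\tilde x$, hence of special quasi-endomorphisms at $x$. Let $J_\Theta\subset J_x$ be the orthogonal complement of $i(\Theta)^\perp\otimes E$, and define $J_\Theta'\subset J_{x'}$ likewise. The quasi-isogeny maps $J_\Theta$ to $J'_\Theta$. By (K1) and (K2) it induces the identity on the orthogonal complement of $\Pic X$, in every cohomology theory. Up to isogeny, our two Abelian varieties are the products of $\Pic X\otimes E$ with $J_\Theta$ and with $J_\Theta'$. The claim follows, and with it (i).

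\emph{The Torelli property.} Let $f:J(X)\rightarrow J(X')$ be as in (iii). Being $\O$-linear, it induces isometries $f^p$ of \'etale and $f_p$ of rational crystalline cohomology. The map $f^p$ is integral. The map $f_p$ respects the lattices $P_0=H\cap\phi H$. By lemma \ref{lattice} it also respects the lattices $H=P_0+\phi^{-1}P_0$.

Choose a primitive ample class $\xi$ such that $\xi'=f(\xi)$ is ample. Use one datum for both surfaces, choose $\beta$ for $X$, and put $\beta'=f^p\beta$. Let $x$ and $x'$ be the resulting points. The identity of $C\otimes E$ and the restriction of $f$ define an $\O$-linear quasi-isogeny $J_x\rightarrow J_{x'}$, which preserves the polarizations and the level structures. By (K2) it carries $H_x$ to $H_{x'}$, so it is prime to $p$.

Hence $\theta(x)=\theta(x')$ at every level, and $x=x'$ by theorem \ref{moduli}. By (K1) there is an isomorphism $g:(X,\xi,\beta)\rightarrow(X',\xi',\beta')$. It induces $f^p$, so $J(g)=f$. It is unique, because automorphisms of $X$ act faithfully on crystalline cohomology \cite[Corollary 2.5]{ogus1}.

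Finally, let $f$ be any $\O$-linear isomorphism preserving $b$. For $\delta\in\Pic X'$ of self-intersection $-2$, the endomorphism $1+\delta\circ\delta^t\circ b$ of $J(X')$ induces the reflection in $\delta$, where we identify $E^t$ with $E$. After composing $f$ with $\pm1$ and with such reflections, it preserves the ample cones, and (iii) applies. \qed

\subsection{Conclusions}

If $p$ does not divide the degree, one may also take $L=\xi_0^\perp\otimes\z_{(p)}$, and then the period map is an open immersion \cite[Section 5]{mp2}. By theorem \ref{moduli}, the polarized K3 surfaces of that degree with level structure which are neither ordinary nor superspecial form an open subscheme of a moduli space $\N_K^\circ$ of quaternionic Abelian $21$-folds.

\begin{proof}[Proof of corollary \ref{micro}]
Let $G$ be the neutral component of the $\ell$-adic monodromy group of $E\times J(X)$ over a finitely generated field. It acts on $V_\ell E$ by scalars, and it acts orthogonally on the $22$-dimensional space $\Hom_\O(V_\ell E,V_\ell J(X))$. By Zarhin's theorem and (ii), the invariants in this space are $\Pic X\otimes\q_\ell$. Their orthogonal complement $R$ has odd dimension and no invariants.

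Zarhin's conjecture asserts that $V_\ell J(X)$, and hence $R$, is a minuscule representation of $G^{der}$. For a self-dual minuscule representation, the space of invariants has even codimension \cite[Subsection 2.5]{bultel}. So $R^{G^{der}}$ would be an orthogonal representation of odd dimension of the torus $G/G^{der}$. Such a representation contains the weight zero, which contradicts $R^G=0$.
\end{proof}

\end{document}
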